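\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\bv}[1]{\mathbf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\score}{score}

\title{Universal Sparsifiers and Deterministic Linear-Time Decoding\\ Near the Gilbert--Varshamov Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Binary codes of dimension $k$ and relative distance $(1-\eps)/2$ exist with length $O(k/\eps^2)$, and Ta-Shma gave explicit codes of length $k/\eps^{2+o(1)}$. We construct explicit codes of length $k/\eps^{2+o(1)}$ and the same distance that can be list decoded from a $(1-\sqrt\eps)/2$ fraction of errors, the Johnson radius, in \emph{deterministic} time $k\cdot\poly(1/\eps)$. This holds for all $k$ and $\eps$. At this length, the earlier decoder reaching the Johnson radius has a running time whose exponent depends on $\eps$. The earlier near-linear time decoders are randomized and stop well short of that radius.

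Our starting point is the theorem of Bhattacharjee, Dexter, Musco, Ray, Sachdeva and Woodruff that one spectral expander sparsifies all positive semidefinite matrices at once. Applying it inside every cloud of an iterated zig-zag product, we obtain a constant degree expander on which every bounded matrix has a low-rank approximation computable in deterministic linear time. This lets a decoder assemble local lists into global messages. We reach the Gilbert--Varshamov exponent by chaining the resulting codes, so that the evaluation points used to hash one code serve as the coordinates of the next.
\end{abstract}

\section{Introduction}

A basic goal of coding theory is to find explicit binary codes that are as good as random ones and can be decoded quickly. A linear code $C:\F_2^k\to\F_2^N$ is \emph{$\eps$-balanced} if every $x\ne0$ satisfies
\begin{equation}\label{eq:bias}
\Big|\frac1N\sum_{i=1}^N(-1)^{C(x)_i}\Big|\le\eps .
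\end{equation}
Such a code has relative distance at least $(1-\eps)/2$. By the Johnson bound, its lists stay short up to a $(1-\sqrt\eps)/2$ fraction of errors.

The Gilbert--Varshamov (GV) bound achieves \eqref{eq:bias} with $N=O(k/\eps^2)$, which is optimal up to a factor $O(\log(1/\eps))$; see \cite{AGHP92}. Ta-Shma \cite{Ta17} achieved $N=k/\eps^{2+o(1)}$ explicitly and left efficient decoding open. Two kinds of decoders followed. Those based on the sum-of-squares hierarchy \cite{JQST20,RR23} eventually reached the Johnson radius, in time $N^{O_\eps(1)}$. Those based on weak regularity \cite{JST21,BD22} run in time $\widetilde O_\eps(N)$, but they are randomized and correct only a $1/2-\eps^{o(1)}$ fraction of errors. This leaves the following question.
\begin{center}
\emph{Can explicit $\eps$-balanced codes of length $k/\eps^{2+o(1)}$ be decoded up to the Johnson radius\\ deterministically, in time linear in $k$ and polynomial in $1/\eps$?}
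\end{center}
As far as we know, linear time was open even for unique decoding with fixed $\eps$, and the Johnson radius was open even with time $\poly(k/\eps)$.

\subsection{Our Results}

We answer the question affirmatively. Table \ref{tab} compares the result with earlier decoders.

\begin{restatable}[Linear-Time Decoding Near the GV Bound]{theorem}{mainthm}\label{thm:main}
For every $k\ge1$ and $\eps\in(0,1/4)$ there is an explicit $\eps$-balanced linear code $C:\F_2^k\to\F_2^N$ with
\[
N\le\frac{k}{\eps^2}\cdot2^{O\left(\sqrt{\log(1/\eps)\log\log(1/\eps)}\right)}
\]
that can be encoded in time $k\cdot\poly(1/\eps)$. Given any word in $\F_2^N$, a deterministic algorithm finds all codewords within distance $(1-\sqrt\eps)N/2$ of it in time $k\cdot\poly(1/\eps)$. There are at most $2/\eps$ of them.
\end{restatable}

Since $(1-\sqrt\eps)/2\ge(1-\eps)/4$, this includes unique decoding up to half the designed distance. The code is different from Ta-Shma's. The exponent in $\poly(1/\eps)$ is a large absolute constant, which we have not optimized.

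\begin{table}[h]
\centering\small
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Reference}&\textbf{Construction}&\textbf{Fraction of Errors}&\textbf{Decoding Time}\\\hline
\cite{JQST20}&explicit&$1/2-\eps^{o(1)}$&$N^{O_\eps(1)}$\\
\cite{JST21}&explicit&$1/2-\eps^{o(1)}$&$\widetilde O_\eps(N)$, randomized\\
\cite{BD22}&randomized&$1/2-\eps^{o(1)}$&$\widetilde O_\eps(N)$, randomized\\
\cite{RR23}&explicit&up to $(1-\sqrt\eps)/2$&$N^{O_\eps(1)}$\\\hline
Theorem \ref{thm:main}&explicit&$(1-\sqrt\eps)/2$&$N\cdot\poly(1/\eps)$, deterministic\\\hline
\end{tabular}
\caption{Decoders for $\eps$-balanced codes of rate $\eps^{2+o(1)}$. For rate $\eps^{2+\alpha}$ with fixed $\alpha$, \cite{JQST20} also give unique decoding in time $N^{O_\alpha(1)}$.}\label{tab}
\end{table}

\noindent\textbf{Universal Sparsifiers with Fast Algorithms.}
Bhattacharjee et al.\ \cite{BDM24} show that the entries of a positive semidefinite (PSD) matrix on the edges of an expander approximate the whole matrix (Fact \ref{fact:univ}). They then compute singular vectors deterministically by running the power method from all $n$ basis vectors, which takes quadratic time. We choose the expander so that brute force is needed only on small pieces.

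A \emph{labeling} of a $d$-regular graph assigns a square matrix $\bv M_e$ to each arc $e$. The \emph{matrix of the labeling} is the block matrix $\bv A$ with blocks $\bv A_{uv}=\frac1d\sum_{e:u\to v}\bv M_e$.

\begin{restatable}[Linear-Time Low-Rank Approximation on an Expander]{theorem}{svdthm}\label{thm:svd}
Let $n$ and $L\ge2$ be powers of two, and let $R=2^{12}L^4$. There is an explicit $R^{96}$-regular graph $G_{n,L}$ on $n$ vertices with $\lambda(G_{n,L})\le1/R$ and the following property. Let $\bv A$ be the matrix of a labeling by $L\times L$ matrices with $O(\log L)$-bit entries in $[-1,1]$. In deterministic time $n\cdot\poly(L)$ one can compute $\bv X\in\R^{nL\times R}$ with
\[
\|\bv X\|_2\le1\qquad\text{and}\qquad\|\bv A-\bv X\bv X^T\bv A\|_2\le1/L .
\]
\end{restatable}

\noindent\textbf{From Sparsifiers to Codes.}
Theorem \ref{thm:svd} yields codes with short symbols that come within polylogarithmic factors of both the Singleton and the Johnson bounds. For a set $P$ of (position, symbol) pairs and a word $y$, let $\agr(P,y)=|\{u:(u,y_u)\in P\}|$.

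\begin{restatable}[Linear-Time List Recovery with Short Symbols]{theorem}{shortthm}\label{thm:short}
For every large enough $q=2^s$ there is an integer $\Lambda=\Theta(s^{18})$ such that the following holds. For every power of four $k$ and power of two $D\le q$, there is an explicit linear map $Y:\F_2^k\to(\F_2^\Lambda)^{kD}$, computable in time $k\cdot\poly(q)$, such that:
\begin{enumerate}
\item[(a)] If $x\ne0$, then $Y(x)$ has fewer than $\Lambda k$ zero symbols.
\item[(b)] Given a set $P$ of pairs with $1\le|P|\le kq^2$, a deterministic $k\cdot\poly(q)$ time algorithm outputs $\poly(q)$ messages, including every $x$ with $\agr(P,Y(x))^2\ge\Lambda k|P|$.
\end{enumerate}
\end{restatable}

\noindent\textbf{Reaching the GV Exponent.}
The standard way to make $Y$ binary is to view each symbol as a polynomial, evaluate it at a point, and apply the Hadamard code \cite{AGHP92}. The position, the point and the Hadamard coordinate each cost a factor of about $1/\eps$, giving length $k/\eps^3$. We merge the first two costs. We take a sequence of evaluation points from a small field, and use the earlier points to index the symbol that is evaluated at the next one.

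\subsubsection{Relation to Prior Work}

Our contribution concerns decoding. The overhead $2^{\widetilde O(\sqrt{\log(1/\eps)})}$ in Theorem \ref{thm:main} is smaller than Ta-Shma's, but overheads of this form appear in \cite{BD22} and, for explicit codes, in \cite{CC25}. If distance near the GV bound is not required, Guruswami and Rudra \cite{GR08} obtain a better tradeoff between rate and list decoding radius in polynomial time.

Guruswami and Indyk \cite{GI03} first combined local lists spectrally, obtaining linear time list decoding at very small rates; see also \cite{DHK19}. Over large constant alphabets, Srivastava and Tulsiani \cite{ST25} reach capacity in randomized near-linear time, and Fathollahi, Ron-Zewi and Wootters \cite{FRW26} do so in deterministic time $N^{1+\tau}$ for any fixed $\tau>0$. Section \ref{sec:recovery} is closest to \cite{ST25}. It uses the same code architecture \cite{ABN92,AEL95}, but replaces their randomized regularity algorithm by Theorem \ref{thm:svd}, and their exponential enumeration by a clustering step.

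\subsection{Road Map}

Section \ref{sec:prelim} collects the results we use. Section \ref{sec:svd} proves Theorem \ref{thm:svd}, Section \ref{sec:recovery} derives Theorem \ref{thm:short} from it, and Section \ref{sec:binary} derives Theorem \ref{thm:main}.

\section{Notation and Preliminaries}\label{sec:prelim}

Logarithms are base two. Times refer to a RAM with words of logarithmic length, and a $b$-bit number is a dyadic rational with $b$ binary digits. An object is \emph{explicit} if a description can be computed deterministically in time polynomial in its parameters. This is done once, and all algorithms are given the description.

\medskip\noindent\textbf{Matrices.}
We write $\|\cdot\|_2$ and $\|\cdot\|_F$ for the spectral and Frobenius norms, and $\bv J$ for the all ones matrix. The $j$th singular value is $\sigma_j$, taken to be zero beyond the dimension. We also use the norm $\|\bv T\|_{(R)}=(\sum_{j\le R}\sigma_j(\bv T)^2)^{1/2}$. A \emph{contraction} has spectral norm at most $1$. The next fact follows by approximately diagonalizing $\bv T\bv T^T$ with Jacobi's method \cite{GV13}, then slightly shrinking and rounding the top eigenvectors.

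\begin{fact}[Dense Low-Rank Approximation]\label{fact:dense}
Given a rational matrix $\bv T$ with at most $m$ rows and columns, an integer $R$ and $\xi>0$, one can compute a contraction $\bv X$ with $R$ columns and $\|\bv T-\bv X\bv X^T\bv T\|_2\le\sigma_R(\bv T)+\xi$. The algorithm is deterministic and polynomial in the input length, $R$ and $1/\xi$. The entries of $\bv X$ have $O(\log(mR(2+\|\bv T\|_2/\xi)))$ bits.
\end{fact}

\noindent\textbf{Expander Graphs.}
Graphs are regular and may have loops and parallel edges. Each arc $e$ has a reverse $\bar e$. If $G$ has $n$ vertices and normalized adjacency matrix $\bv S$, then $\lambda(G)=\|\bv S-\bv J/n\|_2$. If $\bv\Pi$ is the coordinate projection onto at most $\rho n$ vertices, then
\begin{equation}\label{eq:small}
\|\bv\Pi\bv S\|_2\le\sqrt\rho+\lambda(G)\qquad\text{and}\qquad\|\bv\Pi\bv S\bv\Pi\|_2\le\rho+\lambda(G).
\end{equation}

\begin{fact}[Explicit Expanders]\label{fact:exp}
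For all powers of two $n$ and $R\ge2$, there is an explicit $R^{48}$-regular graph on $n$ vertices with $\lambda\le R^{-2}$.
\end{fact}

Indeed, the Margulis--Gabber--Galil graphs on $m^2$ vertices have degree $8$ and $\lambda\le5\sqrt2/8$ \cite{HLW06}. Double their arcs, or tensor with the complete graph with loops on two vertices, and take the $(12\log R)$th power.

\begin{fact}[Expanders are Universal Sparsifiers; {\cite[Theorem 2 and the remark after its proof]{BDM24}}]\label{fact:univ}
If $\bv S$ is symmetric and $\|\bv S-\bv J/n\|_2\le\lambda$, then every PSD matrix $\bv K$ satisfies
$-\lambda\diag(\bv K)\preceq\bv K\circ(\bv S-\bv J/n)\preceq\lambda\diag(\bv K)$,
where $\circ$ is the entrywise product.
\end{fact}

Let $\bv f_u,\bv g_u$ be vectors in an inner product space. Apply Fact \ref{fact:univ} to the Gram matrices of $(\bv f_u+\bv g_u)_u$ and $(\bv f_u-\bv g_u)_u$, evaluate at the all ones vector, and subtract. This gives
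\begin{equation}\label{eq:mix}
\sum_{u,v}\bv S_{uv}\langle\bv f_u,\bv g_v\rangle\le\frac1n\sum_{u,v}\langle\bv f_u,\bv g_v\rangle+\frac\lambda2\sum_u\big(\|\bv f_u\|^2+\|\bv g_u\|^2\big).
\end{equation}

\noindent\textbf{Codes.} We use two classical decoders.

\begin{fact}[Spielman \cite{Spi96}]\label{fact:spiel}
There are a constant $\delta\in(0,1)$ and a constant power of two $c_0$ such that, for every $k$, some explicit linear code $\F_2^k\to\F_2^{c_0k}$ can be encoded, and decoded from a $2\delta$ fraction of errors, in deterministic time $O(k)$.
\end{fact}

\begin{fact}[Sudan \cite{Sud97}, with root finding from \cite{RR00}]\label{fact:sudan}
Given a nonempty $P\subseteq\F\times\F$ and an integer $\kappa\ge1$, one can compute in deterministic time $\poly(|\F|,\kappa)$ a list of at most $\sqrt{|P|/\kappa}$ polynomials of degree less than $\kappa$. It contains every such polynomial that passes through at least $2\sqrt{\kappa|P|}$ points of $P$.
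\end{fact}

\section{Linear-Time Algorithms on a Universal Sparsifier}\label{sec:svd}

We first use Fact \ref{fact:univ} to show that a bounded matrix supported on an expander has few large singular values. A zig-zag product has a small expander in every cloud, so each cloud can be replaced by a few vectors. What remains is the same problem on a much smaller graph, and we recurse as in a multigrid method.

\subsection{Singular Values of Matrices Supported on an Expander}

The following lemma is a block version of the local-to-global principle of \cite{BRS11}. Its bound does not depend on the dimensions of the blocks.

\begin{lemma}[Few Large Singular Values]\label{lem:few}
Let $\bv S$ be the normalized adjacency matrix of an $n$-vertex graph with $\lambda\le1/R$. Let $\bv T$ be a block matrix with $\|\bv T_{uv}\|_F^2\le\bv S_{uv}\bv B_{uv}$, where $\bv B\in\R^{n\times n}$ is entrywise nonnegative. Then $\|\bv T\|_{(R)}\le2\sqrt{\|\bv B\|_2}$. In particular, if $\|\bv T_{uv}\|_F\le\beta\bv S_{uv}$ for all $u,v$, then $\sigma_R(\bv T)\le2\beta/\sqrt R$.
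\end{lemma}

\begin{proof}
Assume $\bv T\ne\bv0$ and let $\bv Z$ be its best rank-$R$ approximation, so that $\langle\bv T,\bv Z\rangle=\|\bv Z\|_F^2=\|\bv T\|_{(R)}^2$. Let $\nu\le\sqrt R\|\bv Z\|_F$ be the sum of the singular values of $\bv Z$. Write $\bv Z=\bv X\bv Y^T$ with $\|\bv X\|_F^2=\|\bv Y\|_F^2=\nu$. In terms of the block rows $\bv X_u,\bv Y_v$, define
\[
a_u=\Big(\frac{\|\bv X_u\|_F^2}{\nu}+\frac1n\Big)^{1/2},\quad
b_v=\Big(\frac{\|\bv Y_v\|_F^2}{\nu}+\frac1n\Big)^{1/2},\quad
\bv f_u=\frac{\bv X_u^T\bv X_u}{a_u},\quad
\bv g_v=\frac{\bv Y_v^T\bv Y_v}{b_v}.
\]
Then $\langle\bv f_u,\bv g_v\rangle=\|\bv Z_{uv}\|_F^2/(a_ub_v)\le n\|\bv Z_{uv}\|_F^2$. Also $\|\bv f_u\|_F^2\le\nu\|\bv X_u\|_F^2$, and likewise for $\bv g_v$. So \eqref{eq:mix} gives
\[
\sum_{u,v}\bv S_{uv}\frac{\|\bv Z_{uv}\|_F^2}{a_ub_v}\le\|\bv Z\|_F^2+\lambda\nu^2\le2\|\bv Z\|_F^2 .
\]
Since $\sum_ua_u^2=\sum_vb_v^2=2$, we have $\sum_{u,v}\bv B_{uv}a_ub_v\le2\|\bv B\|_2$. By Cauchy--Schwarz,
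\[
\|\bv Z\|_F^2=\langle\bv T,\bv Z\rangle\le\sum_{u,v}\sqrt{\bv S_{uv}\bv B_{uv}}\,\|\bv Z_{uv}\|_F\le2\sqrt{\|\bv B\|_2}\,\|\bv Z\|_F .
\]
For the last claim take $\bv B=\beta^2\bv S$.
\end{proof}

\subsection{Coarsening a Zig-Zag Product}

Let $G'$ be $B$-regular, and let $H$ be $h$-regular on $B$ vertices, where $B$ and $h$ are powers of four. The vertices of the \emph{zig-zag product} $G$ \cite{RVW02} are the arcs of $G'$. The $B$ arcs leaving a vertex of $G'$ form a \emph{cloud}, on which we place a copy of $H$. Write $a[p]$ for the $p$th neighbor of $a$ in its cloud. For each arc $a$ of $G'$ and each $p,p'\in[h]$, the graph $G$ has an arc $(a,p,p')$ from $a[p]$ to $\bar a[p']$.

Thus $G$ is $h^2$-regular. Its normalized adjacency matrix is $\bv H\bv Z\bv H$, where $\bv H$ applies $H$ in every cloud and $\bv Z$ is the permutation $a\mapsto\bar a$. Replacing each $\bv H$ by the average over the cloud shows that $\lambda(G)\le\lambda(G')+2\lambda(H)$.

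\begin{lemma}[Coarsening]\label{lem:coarse}
Suppose $\lambda(H)\le R^{-2}$. Let $\bv A$ be the matrix of a labeling of $G$ with $\|\bv M_e\|_F\le\beta$, where $\beta\ge1$. One can compute block diagonal contractions $\bv P,\bv Q$ with $R$ columns per cloud, and a labeling of $G'$ by $R\times R$ matrices of Frobenius norm at most $2\beta$, whose matrix $\bv A'$ satisfies
\[
\|\bv A-\bv P\bv P^T\bv A\|_2\le\frac{3\beta}{\sqrt R},\qquad
\|\bv A-\bv A\bv Q\bv Q^T\|_2\le\frac{3\beta}{\sqrt R},\qquad
\|\bv A'-\bv P^T\bv A\bv Q\|_2\le\frac{8\beta}{\sqrt R}.
\]
The time per cloud is polynomial in $B$, $h$, $R$ and the bit size of a label.
\end{lemma}

\begin{proof}
\textbf{Step 1: Compressing the Clouds.}
Factor $\bv A=\bv T\bv W$, where
\[
\bv W\bv y=h^{-1/2}\big(\bv y_{\bar a[p']}\big)_{a,p'},\qquad
\bv T_{va}=h^{-3/2}\sum_{p:\,a[p]=v}\big[\bv M_{(a,p,1)},\ldots,\bv M_{(a,p,h)}\big].
\]
The map $\bv W$ is an isometry. The matrix $\bv T$ has one diagonal block per cloud, and $\|\bv T_{va}\|_F\le\beta\bv H_{va}$. By Lemma \ref{lem:few}, each diagonal block has $\sigma_R\le2\beta/\sqrt R$. Applying Fact \ref{fact:dense} to each block gives $\bv P$ and the first bound. The same procedure applied to the labels $\bv M_{\bar e}^T$, whose matrix is $\bv A^T$, gives $\bv Q$ and the second bound.

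\medskip\noindent\textbf{Step 2: Trimming.}
The labels of $\bv P^T\bv A\bv Q$ may be large, so we delete some arcs. Fix a cloud and let $\bv P_v$ be the block rows of its block of $\bv P$. Then $\sum_v\bv P_v^T\bv P_v\preceq\bv I_R$. Call $v$ \emph{heavy} if $B\|\bv P_v\|_F^2>R^2$. At most $B/R$ vertices are heavy.

Let $\bv F_v=\bv0$ for heavy $v$ and $\bv F_v=B\bv P_v^T\bv P_v$ otherwise. Their average $\bar{\bv F}$ satisfies $\bar{\bv F}\preceq\bv I$, and $\sum_v\|\bv F_v\|_F^2\le BR^3$. Call $a$ \emph{overloaded} if $\|\frac1h\sum_p\bv F_{a[p]}-\bar{\bv F}\|_F>1$. The squares of these deviations sum to at most $\lambda(H)^2BR^3$, so at most $B/R$ vertices are overloaded. Every other $a$ satisfies
\begin{equation}\label{eq:load}
\frac1h\sum_p\bv F_{a[p]}\preceq2\bv I .
\end{equation}

Delete $(a,p,p')$ if $a[p]$ is heavy or $a$ is overloaded for $\bv P$, or if $\bar a[p']$ is heavy or $\bar a$ is overloaded for $\bv Q$. Let $\widetilde{\bv A}$ be $\bv A$ with the deleted labels set to zero. The matrix of block norms of $\bv A-\widetilde{\bv A}$ is entrywise at most
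\[
\beta\big(\bv\Pi_1\bv H\bv Z\bv H+\bv H\bv\Pi_2\bv Z\bv H+\bv H\bv Z\bv\Pi_3\bv H+\bv H\bv Z\bv H\bv\Pi_4\big),
\]
where each $\bv\Pi_i$ selects at most a $1/R$ fraction of each cloud. By \eqref{eq:small}, each of the four products has norm at most $2/\sqrt R$. Hence $\|\bv A-\widetilde{\bv A}\|_2\le8\beta/\sqrt R$.

\medskip\noindent\textbf{Step 3: The New Labels.}
Give the arc $a$ of $G'$ the label
\[
\bv M'_a=\frac B{h^2}\sum_{(p,p')\text{ not deleted}}\bv P_{a[p]}^T\bv M_{(a,p,p')}\bv Q_{\bar a[p']}.
\]
Then $\bv A'=\bv P^T\widetilde{\bv A}\bv Q$, which gives the third bound. If the sum is nonempty, it ranges over a product set, and $\bv M'_a=\widehat{\bv P}^T\widehat{\bv M}\widehat{\bv Q}$. Here $\widehat{\bv P}$ stacks the blocks $\sqrt{B/h}\,\bv P_{a[p]}$ with $a[p]$ not heavy, $\widehat{\bv Q}$ is analogous, and $\widehat{\bv M}$ has blocks $\bv M_{(a,p,p')}/h$. By \eqref{eq:load}, $\|\widehat{\bv P}\|_2,\|\widehat{\bv Q}\|_2\le\sqrt2$. Since $\|\widehat{\bv M}\|_F\le\beta$, we get $\|\bv M'_a\|_F\le2\beta$.
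\end{proof}

\subsection{The Recursive Algorithm}

\svdthm*
\begin{proof}
Let $R_i=16^iR$ and $d_i=R_i^{96}$. Put $n_0=n$, and $n_{i+1}=n_i/d_{i+1}$ as long as $n_i\ge d_{i+1}$. Let $t$ be the last index. By Fact \ref{fact:exp}, choose a $d_t$-regular graph $G_t$ on $n_t$ vertices with $\lambda\le R_t^{-4}$. For $i<t$, choose an $R_i^{48}$-regular graph $H_i$ on $d_{i+1}$ vertices with $\lambda\le R_i^{-2}$, and let $G_i$ be the zig-zag product of $G_{i+1}$ and $H_i$. Then $G_i$ is $d_i$-regular on $n_i$ vertices. Set $G_{n,L}=G_0$, so that $\lambda(G_{n,L})\le2\sum_iR_i^{-2}\le1/R$.

Starting from $\bv A_0=\bv A$, apply Lemma \ref{lem:coarse} with rank $R_i$ to obtain $\bv P_i,\bv Q_i,\bv A_{i+1}$. The labels at level $i$ have Frobenius norm at most $\beta_i=2^iL$. With $\eta=L/\sqrt R=1/(64L)$, we have $\beta_i/\sqrt{R_i}=2^{-i}\eta$. Lemma \ref{lem:few} gives $\sigma_R(\bv A_0)\le2\eta$, and Weyl's inequality gives $\sigma_R(\bv A_{i+1})\le\sigma_R(\bv A_i)+8\cdot2^{-i}\eta$. So $\sigma_R(\bv A_t)\le18\eta$.

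Write $e_i=\|\bv A_i-\bv X_i\bv X_i^T\bv A_i\|_2$. Fact \ref{fact:dense} gives a contraction $\bv X_t$ with $R$ columns and $e_t\le19\eta$. For $i<t$ let $\bv X_i=\bv P_i\bv X_{i+1}$, which is again a contraction. Then
\[
\bv A_i-\bv X_i\bv X_i^T\bv A_i=(\bv A_i-\bv P_i\bv P_i^T\bv A_i)+\bv P_i(\bv I-\bv X_{i+1}\bv X_{i+1}^T)\bv P_i^T\bv A_i .
\]
Lemma \ref{lem:coarse} gives $\|\bv P_i^T\bv A_i-\bv A_{i+1}\bv Q_i^T\|_2\le11\cdot2^{-i}\eta$, so $e_i\le e_{i+1}+14\cdot2^{-i}\eta$. Hence $e_0\le47\eta\le1/L$, and we output $\bv X_0$.

\medskip\noindent\textbf{Runtime Analysis.}
All arithmetic outside Fact \ref{fact:dense} is exact. Entries of $\bv P_i,\bv Q_i$ have $O(\log R_i)$ bits, so label entries at level $i$ have $O(\log^2R_i)$ bits. Since $d_1\cdots d_t\le n$, entries of each $\bv X_i$ have $O(\log(nR))$ bits. Level $i$ therefore costs $n_iR_i^c$ for an absolute constant $c$. This includes level $t$, because $n_t<d_{t+1}$. As $n_i\le n\cdot16^{-i(i+1)/2}$, the total is at most $nR^c\sum_i16^{ci-i(i+1)/2}=O(nR^c)$.
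\end{proof}

\section{Applications to Deterministic List Recovery}\label{sec:recovery}

Suppose every vertex holds a list of guesses for the values of an unknown word on its neighbors. We show that, after projection by the matrix $\bv X$ of Theorem \ref{thm:svd}, the correct guesses form a tight cluster. Any point of the cluster reveals most of the word.

\medskip\noindent\textbf{Section Roadmap.}
Section \ref{sec:sync} finds these clusters. Section \ref{sec:large} turns this into a code with long symbols, and Section \ref{sec:short} shortens the symbols to prove Theorem \ref{thm:short}.

\subsection{Synchronizing Local Lists}\label{sec:sync}

We find clusters by repeated halving, a standard method for geometric and kernel samples \cite{CM96,Phi13}.

\begin{lemma}[Deterministic Sampling]\label{lem:halve}
Let $N,m$ be powers of two and let $g$ be even. Given $N$ points in the unit ball of $\R^R$, one can select at most $m$ of them so that the average of $\bv p^{\otimes g}$ changes by at most $10/\sqrt m$ in Euclidean norm. This takes $O(Nm)$ additions and evaluations of $\langle\bv p,\bv p'\rangle^g$.
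\end{lemma}

\begin{proof}
To halve a block of $b$ points, pair them up and process the pairs in order. From each pair keep $\bv p$ and discard $\bv p'$, chosen so that $\bv p^{\otimes g}-\bv p'^{\otimes g}$ has nonpositive inner product with the sum of the earlier differences. Each difference has squared norm at most $2$, so their sum has squared norm at most $b$. The average thus moves by at most $1/\sqrt b$. The cost is $O(b^2)$.

In round $i=0,1,\ldots$ there are $N_i=N/2^i$ points. While $N_i>m$, split them into blocks of size $b_i=\min(N_i,m2^{\lfloor i/2\rfloor})$ and halve each block. Summing geometric series, the total error is $\sum_ib_i^{-1/2}\le10/\sqrt m$ and the total cost is $O(\sum_iN_ib_i)=O(Nm)$.
\end{proof}

Let $L$ be a large power of two and let $\delta$ be as in Fact \ref{fact:spiel}. Let $g$ be the least even integer with $g\ge4\ln(16L)/\delta$, let $\tau$ be the largest power of $1/2$ with $\tau\le1/(14g)$, and set
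\[
\gamma=(\tau/8)^8=\Theta(\log^{-8}L).
\]
For large $L$ we have $1/L\le\gamma\le\delta$. Let $n$ be a power of four. Let $G$ be $G_{n,L}$ with all arcs repeated equally often, so that its degree $d\le\poly(L)$ is a power of two.

Suppose each arc $e$ carries a map $\pi_e:[L]\to[L]$. Call $x\in[L]^n$ \emph{consistent} if there are a set $T$ of at least $n/2$ vertices and indices $(j_v)_{v\in T}$ for which at most $\gamma nd$ arcs are bad. Here $e:u\to v$ is \emph{bad} if $v\in T$ and $\pi_e(j_v)\ne x_u$.

\begin{lemma}[Synchronization]\label{lem:sync}
In deterministic time $n\cdot\poly(L)$ one can compute $O(L^2)$ words such that every consistent $x$ differs from one of them in at most $\delta n$ places.
\end{lemma}

\begin{proof}
Let column $j$ of $\bv M_e$ be the standard basis vector $\bv e_{\pi_e(j)}$, and let $\bv A$ be the matrix of this labeling. Average the labels over repeated arcs and compute $\bv X$ by Theorem \ref{thm:svd}. Form the $nL$ points
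\[
\bv p_{v,j}=(1-2\tau)\sqrt n\,\bv X^T\bv A\bv e_{(v,j)},
\]
replacing any point of norm greater than $1$ by zero. Apply Lemma \ref{lem:halve} with $m=2^{16}L^2$. For each selected $\bv p$, output the word whose $u$th entry is an index $i$ maximizing $|(\bv X\bv p)_{(u,i)}|$. All numbers have $O(g\log(nL))$ bits, so the time is as claimed.

\medskip\noindent\textbf{The Correct Columns are Nearly Rank One.}
Fix a consistent $x$. Let $\bv S$ be the normalized adjacency matrix of $G$, let $\lambda=\lambda(G)$, and let $\bv S'$ be the part of $\bv S$ due to bad arcs. At most $\sqrt\gamma n$ rows of $\bv S'$ have sum above $\sqrt\gamma$. By \eqref{eq:small}, these rows form a matrix of norm at most $\gamma^{1/4}+\lambda$. The other rows form a matrix with row sums at most $\sqrt\gamma$ and column sums at most $1$, so of norm at most $\gamma^{1/4}$. Thus $\|\bv S'\|_2\le3\gamma^{1/4}$.

Let $\bv U$ map $\bv e_u$ to $\bv e_{(u,x_u)}$. Let $\bv V$ map $\bv e_v$ to $\bv e_{(v,j_v)}$ for $v\in T$ and to zero otherwise, and let $\bv\Pi$ project onto $T$. Only bad arcs contribute to $\bv A\bv V-\bv U\bv S\bv\Pi$, so its $(u,v)$ block has squared norm at most $2\bv S_{uv}\bv S'_{uv}$. Lemma \ref{lem:few} gives $\|\bv A\bv V-\bv U\bv S\bv\Pi\|_{(R)}\le5\gamma^{1/8}$. Let $\bv z=\bv U\bv1/\sqrt n$, a unit vector. Replacing $\bv S$ by $\bv J/n$, we get
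\begin{equation}\label{eq:rankone}
\bv A\bv V=\bv z\bv1_T^T/\sqrt n+\bv E,\qquad\|\bv E\|_{(R)}\le5\gamma^{1/8}+\lambda\sqrt R\le\tau .
\end{equation}

\noindent\textbf{The Cluster.}
Let $\bv y=\bv X^T\bv z$. Multiplying \eqref{eq:rankone} by $\bv I-\bv X\bv X^T$ gives
\[
\|(\bv I-\bv X\bv X^T)\bv z\|_2\le\sqrt2\,(1/L+\tau)\le3\tau,
\]
so $1-3\tau\le\|\bv y\|_2^2\le1$. Since $\bv X$ is a contraction with $R$ columns, $\|\bv X^T\bv E\|_F\le\tau$. That is,
\[
\sum_{v\in T}\big\|\sqrt n\,\bv X^T\bv A\bv e_{(v,j_v)}-\bv y\big\|_2^2\le\tau^2n .
\]
At least $n/4$ of these distances are therefore at most $2\tau$. The corresponding points have norm at most $1$ and satisfy $\langle\bv p_{v,j_v},\bv y\rangle\ge(1-2\tau)(1-5\tau)\ge1-7\tau$.

\medskip\noindent\textbf{Rounding.}
The average of $\langle\bv p,\bv y\rangle^g$ over all points is at least $(1-7\tau)^g/(4L)\ge1/(8L)$. By Lemma \ref{lem:halve}, its average over the selected points is at least $1/(16L)$. So some selected $\bv p$ has
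\[
|\langle\bv X\bv p,\bv z\rangle|=|\langle\bv p,\bv y\rangle|\ge(16L)^{-1/g}\ge1-\delta/4 .
\]
For one choice of sign, $\|\pm\bv X\bv p-\bv z\|_2^2\le\delta/2$. Each vertex at which the output differs from $x$ contributes at least $1/(2n)$ to this quantity, so there are at most $\delta n$ such vertices.
\end{proof}

\subsection{Codes with Long Symbols}\label{sec:large}

Fix a large $q=2^s$. Put $L=q^2$, let $\gamma$ be as above, and let $K=(2^{12}L^4)^{96}$ be the degree of $G_{n,L}$. Let $\F$ be a field of characteristic two whose size is a sufficiently large fixed power of $q$. Let $k\ge K$ be a power of four. For each power of two $\ell\le q$, set
\[
n=k/K,\qquad\kappa=c_0K,\qquad d_\ell=64\kappa\ell/\gamma^2 .
\]

\begin{lemma}[List Recovery with Long Symbols]\label{lem:long}
There is an explicit $\F_2$-linear map $B_\ell:\F_2^k\to(\F^{d_\ell})^n$ such that $B_\ell(x)$ has fewer than $n/2$ zero symbols when $x\ne0$. Given a list of at most $\ell$ symbols for each position, one can output $\poly(q)$ messages, including every $x$ whose symbols lie in at least $n/2$ of the lists. Encoding and decoding take deterministic time $k\cdot\poly(q)$.
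\end{lemma}

\begin{proof}
Repeat the arcs of $G_{n,L}$ to reach degree $d=d_\ell$. Give the arcs $e$ leaving each vertex distinct points $\alpha_e\in\F$. Encode $x$ by Fact \ref{fact:spiel} and cut the result into $n$ blocks of $\kappa$ bits. Read block $u$ as the coefficients of a polynomial $g_u$. An arc $e:u\to v$ carries $g_u(\alpha_e)$, and $B_\ell(x)_v$ consists of the values on the arcs entering $v$.

Let $T$ be any set of at least $n/2$ vertices. Call $u$ \emph{good} if at least $d/4$ of its arcs enter $T$. Since $\|(\bv S-\bv J/n)\bv1_T\|_2^2\le\lambda^2n/4$, all but $4\lambda^2n\le\gamma n/2$ vertices are good. If $B_\ell(x)$ vanishes on $T$, then $g_u$ has at least $d/4\ge\kappa$ roots for each good $u$, and so is zero. By Fact \ref{fact:spiel} this forces $x=0$.

To decode, collect at $u$ the at most $\ell d$ points $(\alpha_e,\sigma_e)$, where $e:u\to v$ and $\sigma$ is in the list of $v$. Fact \ref{fact:sudan} returns at most $\sqrt{\ell d/\kappa}=8\ell/\gamma\le L$ polynomials. Let $\pi_e(j)$ be the index of the first of them that agrees on $e$ with the $j$th symbol in the list of $v$. If there is no such symbol or polynomial, let $\pi_e(j)=1$. Run Lemma \ref{lem:sync}, replace each output index by the coefficients of its polynomial, and apply the decoder of Fact \ref{fact:spiel}. Missing or nonbinary blocks are replaced by zero.

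Suppose the symbols of $B_\ell(x)$ are listed on $T$. Since $2\sqrt{\kappa\ell d}\le d/4$, the polynomial $g_u$ is returned at every good $u$. It agrees with some other polynomial returned at $u$ on at most $(8\ell/\gamma)\kappa=\gamma d/8$ arcs. So the word of indices of the $g_u$, completed arbitrarily at the remaining vertices, has at most $(\gamma/2+\gamma/8)nd$ bad arcs. It is therefore consistent. Some output of Lemma \ref{lem:sync} is then correct on all but $(\delta+\gamma/2)n\le2\delta n$ blocks, and it decodes to $x$.
\end{proof}

\subsection{Shortening the Symbols}\label{sec:short}

We encode each long symbol with a Parvaresh--Vardy code \cite{PV05}. The next lemma is the analysis of \cite{GUV09}, in the $\F_2$-linear form observed in \cite{Che10}. We include the proof to make the algorithm explicit. Fix an irreducible $E\in\F[X]$ of degree $d$, which can be found deterministically \cite{Sho90}. For $\deg f<d$, let $f_i=f^{2^i}\bmod E$ and $\mathrm{PV}(f)_\alpha=(f_0(\alpha),\ldots,f_s(\alpha))$ for $\alpha\in\F$. This map is $\F_2$-linear.

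\begin{lemma}[Parvaresh--Vardy List Recovery]\label{lem:pv}
Let $a\ge2(s+1)d$ be even, and let $P\subseteq\F\times\F^{s+1}$ satisfy $2|P|/a\le\ell\le q$. At most $\ell$ polynomials $f$ have $\agr(P,\mathrm{PV}(f))\ge a$, and they can be found in deterministic time $\poly(a,q)$.
\end{lemma}

\begin{proof}
Let $j_0,\ldots,j_s$ denote the binary digits of $j$. Solve for a nonzero polynomial
\[
Q=\sum_{j=0}^{\ell}Q_j(X)\prod_{i=0}^sZ_i^{j_i},\qquad\deg Q_j<a/2,
\]
that vanishes on $P$. One exists since there are $(\ell+1)a/2>|P|$ unknowns. If $f$ has agreement at least $a$, then $Q(X,f_0,\ldots,f_s)$ has $a$ roots and degree below $a/2+(s+1)d\le a$, so it is zero. It stays zero after we divide $Q$ by the largest power of $E$ dividing every $Q_j$. Reducing modulo $E$, we see that $f$ is a root of the nonzero polynomial $\sum_{j\le\ell}Q_jZ^j$ over the field $\F[X]/(E)$. In characteristic two, its roots can be found in deterministic polynomial time \cite{Ber70}.
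\end{proof}

Plain concatenation would fail when the agreements are concentrated in a few long symbols. We prevent this by grouping the short symbols along expander walks, using the hitting property of \cite{AKS87}.

\shortthm*
\begin{proof}
Let $r=6s+1$ and $\Lambda=2^{15}c_0r(s+1)/\gamma^2$. If $k<K$, read $x$ as a polynomial of degree less than $k$ and evaluate it at $kD$ points of $\F$. Then (a) is immediate and (b) follows from Fact \ref{fact:sudan}. So assume $k=nK\ge K$.

\medskip\noindent\textbf{Construction.}
Take the graph of Fact \ref{fact:exp} on $n$ vertices with $R=4$. It has $nq^{576}$ walks with $r$ vertices, and this number divides $kD$. Assign a walk to each of the $kD$ positions, using all walks equally often. By \eqref{eq:small}, for any set $W$ of at most $3n/4$ vertices, the number of positions whose walk stays in $W$ is at most
\begin{equation}\label{eq:walk}
kD\,(3/4+1/8)^{6s}\le kD/q\le k .
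\end{equation}

A \emph{visit} to $v$ is a position together with a step at which its walk is at $v$. Each vertex has $rKD$ visits, and we give them distinct points of $\F$. Read $B_\ell(x)_v$ as a polynomial $f_{\ell,v}$ of degree less than $d_\ell$. The symbol of $Y(x)$ at a position lists $\mathrm{PV}(f_{\ell,v})_\alpha$ for each of its $r$ visits $(v,\alpha)$ and each power of two $\ell\le q$. This takes $O(s^4)$ bits, which we pad to $\Lambda$.

\medskip\noindent\textbf{Decoding.}
Try each power of two $a\in[k,kq]$ with $a\le|P|$ and $a^2\ge\Lambda k|P|/4$. Let $a_0=a/(2n)$, and let $\ell$ be the least power of two with $\ell\ge16r|P|/a$. Then $\ell<32r|P|/a\le128ra/(\Lambda k)$, which gives
\begin{equation}\label{eq:params}
\ell\le q\qquad\text{and}\qquad a_0\ge\frac{\ell\Lambda K}{256r}=2(s+1)d_\ell .
\end{equation}
Each pair in $P$ proposes a value of $\mathrm{PV}(f_{\ell,v})_\alpha$ for each of its $r$ visits. Call $v$ \emph{light} if it receives at most $4r|P|/n\le\ell a_0/2$ proposals. At least $3n/4$ vertices are light. At each of them apply Lemma \ref{lem:pv} with threshold $a_0$, as \eqref{eq:params} allows. Give the other vertices empty lists, and pass all lists to Lemma \ref{lem:long}. There are at most $s+1$ values of $a$, and each takes time $k\cdot\poly(q)$.

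\medskip\noindent\textbf{Correctness.}
Let $x$ satisfy the condition in (b). Its agreement is at most $|P|$, and hence at least $\Lambda k$. Let $a$ be the largest power of two not exceeding it. This value is among those tried. Call $v$ \emph{rich} if agreeing positions make at least $a_0$ visits to $v$. At most $na_0=a/2$ agreeing positions visit a vertex that is not rich. So at least $a/2>k$ positions visit only rich vertices, and by \eqref{eq:walk} more than $3n/4$ vertices are rich. At least $n/2$ vertices are thus both rich and light. Their lists contain $f_{\ell,v}$, so $x$ is output. This proves (b).

For (a), suppose $Y(x)$ has at least $\Lambda k$ zero symbols, and let $P$ pair those positions with the zero symbol. Then $x$ satisfies the condition in (b). At each rich vertex, $f_{\ell,v}$ has at least $a_0\ge d_\ell$ roots and so is zero. Lemma \ref{lem:long} gives $x=0$.
\end{proof}

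\section{Binary Codes Near the Gilbert--Varshamov Bound}\label{sec:binary}

We place one code from Theorem \ref{thm:short} on each level of a forest. Each node holds a polynomial, and its children correspond to evaluation points. A path records the evaluations it passes. A nonzero polynomial vanishes at few children, and few polynomials on any level are zero, so few paths record only zeros. Decoding follows the same idea: if many paths agree with the received word, they must branch on some level, and there Fact \ref{fact:sudan} recovers the polynomials.

\subsection{Construction and Distance}

By padding the message, we may assume that $k$ is a power of four. We may also assume that $\eps$ is below a small constant, since a code for a smaller $\eps$ serves for a larger one. For a large constant $c$, put
\[
\mu=\log(1/\eps),\quad b=\big\lceil\sqrt{\mu\log\mu}\,\big\rceil,\quad t=\Big\lceil\frac{\mu+2b}{b-c\log\mu}\Big\rceil,\quad h=2^b,\quad s=bt,\quad q=h^t .
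\]
Then $t=O(\sqrt{\mu/\log\mu})$ and $s=\mu+O(\sqrt{\mu\log\mu})\le2\mu$. Let $\Lambda$ be given by Theorem \ref{thm:short}, and let $\Gamma=64\Lambda(s+1)^2$. For $c$ large enough, $\log\Gamma\le c\log\mu$, and so
\begin{equation}\label{eq:budget}
\eps q\ge h^2\Gamma^t .
\end{equation}

Let $U_i=[k]\times\F_h^i$. For $0\le i<t$, let $Y_i$ be the map of Theorem \ref{thm:short} with $D=h^i$, its positions indexed by $U_i$. For $u\in U_i$, read the bits of $Y_i(x)_u$ as the coefficients of a polynomial $y_u\in\F_h[X]$ of degree less than $\Lambda$. Define the \emph{record} $\rho_u\in\F_h^i$ of $u\in U_i$ to be empty for $i=0$, and let
\[
\rho_{(u,\alpha)}=\big(\rho_u,\;y_u(\alpha)\big)\qquad\text{for }\alpha\in\F_h .
\]
Identifying $\F_h^t$ with $\F_2^s$, our code is
\[
C(x)_{(u,z)}=\langle z,\rho_u\rangle,\qquad u\in U_t,\ z\in\F_2^s .
\]
It is linear, has length $N=kq^2$, and can be encoded in time $k\cdot\poly(q)$.

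\begin{lemma}[Distance]\label{lem:dist}
The code $C$ is $(\eps/2)$-balanced.
\end{lemma}

\begin{proof}
Let $x\ne0$, and let $Z_i$ count the $u\in U_i$ whose record is zero, so that $Z_0=k$. Such a node has fewer than $\Lambda$ children with zero record unless $y_u=0$. By Theorem \ref{thm:short}(a), fewer than $\Lambda k$ nodes of $U_i$ have $y_u=0$. Hence $Z_{i+1}\le\Lambda Z_i+h\Lambda k$, and so $Z_t\le3h\Lambda^tk$. Averaging over $z$, the left side of \eqref{eq:bias} equals $Z_t/(kq)$. This is at most $\eps/2$ by \eqref{eq:budget}.
\end{proof}

\subsection{Decoding up to the Johnson Radius}

As in \cite{GS00}, we pass the Fourier coefficients of the Hadamard blocks to the outer decoder as weights. For a nonzero $w:U_i\times\F_h^i\to\{0,1,\ldots,q\}$, define the score of a fixed message $x$ by
\[
\score(w)=\Big(\sum_{u\in U_i}w(u,\rho_u)\Big)^2\Big/\sum_{u,\rho}w(u,\rho)^2 .
\]

\begin{algorithm}[H]
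\caption{$\textsc{Decode}(i,w)$}\label{alg}
\begin{algorithmic}[1]
\Require Level $i$ and weights $w:U_i\times\F_h^i\to\{0,\ldots,q\}$.
\State If $i=0$, return.
\For{$\theta=1,2,4,\ldots,q$}
\State Let $P$ be the set of pairs on which $w\ge\theta$.
\State For $(u,\rho)\in U_{i-1}\times\F_h^{i-1}$, let $P_{u,\rho}=\{(\alpha,\beta):((u,\alpha),(\rho,\beta))\in P\}$.
\State Apply Fact \ref{fact:sudan} with $\kappa=\Lambda$ to each nonempty $P_{u,\rho}$.
\State Let $P'$ contain $(u,y)$ if $y$ has binary coefficients and was returned for some $P_{u,\rho}$.
\State If $P'\ne\emptyset$, output the messages found by Theorem \ref{thm:short}(b) for $Y_{i-1}$ and $P'$.
\State Call $\textsc{Decode}(i-1,w')$, where $w'(u,\rho)=\big\lceil\sqrt{|P_{u,\rho}|}\,\big\rceil$.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lemma}[One Level of Decoding]\label{lem:level}
Suppose $i\ge1$ and $\score(w)\ge h^2\Gamma k$. Then for some $\theta$, either Line 7 outputs $x$, or $\score(w')\ge\score(w)/\Gamma$.
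\end{lemma}

\begin{proof}
For a given $\theta$, let $a$ count the $u\in U_i$ with $(u,\rho_u)\in P$. A nonnegative integer is at most the sum of the powers of two not exceeding it. So some $\theta$ has $\theta a\ge\sum_uw(u,\rho_u)/(s+1)$. Since $\theta^2|P|\le\sum w^2$, this $\theta$ satisfies
\begin{equation}\label{eq:thresh}
a^2/|P|\ge\score(w)/(s+1)^2 .
\end{equation}
For $u\in U_{i-1}$, let $a_u\le h$ be the number of points of $P_{u,\rho_u}$ through which $y_u$ passes. Then $a=\sum_ua_u$. Call $u$ \emph{recovered} if $a_u\ge2\sqrt{\Lambda|P_{u,\rho_u}|}>0$. In that case $(u,y_u)\in P'$.

\medskip\noindent\textbf{Case 1: Recovered nodes contribute at least $a/2$.}
Then $\agr(P',Y_{i-1}(x))\ge a/(2h)$. Also $|P'|\le\sum_{u,\rho}\sqrt{|P_{u,\rho}|}\le|P|\le kq^2$. By \eqref{eq:thresh},
\[
\frac{\agr(P',Y_{i-1}(x))^2}{|P'|}\ge\frac{\score(w)}{4h^2(s+1)^2}\ge\Lambda k,
\]
so Line 7 outputs $x$.

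\medskip\noindent\textbf{Case 2: The other nodes contribute at least $a/2$.}
Each of them has $a_u\le2\sqrt\Lambda\,w'(u,\rho_u)$, so $\sum_uw'(u,\rho_u)\ge a/(4\sqrt\Lambda)$. Also $\sum(w')^2\le4|P|$. By \eqref{eq:thresh}, $\score(w')\ge a^2/(64\Lambda|P|)\ge\score(w)/\Gamma$.
\end{proof}

\mainthm*
\begin{proof}
The bound on $N=kq^2$ follows from the bound on $s$, and Lemma \ref{lem:dist} gives \eqref{eq:bias}. Given a received word $f$, compute
\[
w(u,\rho)=\Big|\sum_{z\in\F_2^s}(-1)^{f_{(u,z)}+\langle z,\rho\rangle}\Big|
\]
and run $\textsc{Decode}(t,w)$. Encode each message that is output, and keep the distinct codewords within the required distance of $f$.

Suppose $C(x)$ is within that distance. Then $\sum_uw(u,\rho_u)\ge\sqrt\eps\,kq^2$, while Parseval's identity gives $\sum w^2=kq^3$. By \eqref{eq:budget}, $\score(w)\ge\eps kq\ge h^2\Gamma^tk$. If $x$ were never output, Lemma \ref{lem:level} would give a call of score at least $h^2\Gamma^ik$ at each level $i$. But at level $0$ there are only $k$ pairs, so every score is at most $k$ by Cauchy--Schwarz. Hence $x$ is output.

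Finally, suppose $m$ codewords lie within the radius. View them as vectors in $\{\pm1/\sqrt N\}^N$. Their sum has norm at least $m\sqrt\eps$, and by Lemma \ref{lem:dist} it has squared norm at most $m+m^2\eps/2$. So $m\le2/\eps$.

\medskip\noindent\textbf{Runtime Analysis.}
There are at most $2(s+1)^t\le2q$ calls. Each handles arrays of size at most $kq^2$, takes time $k\cdot\poly(q)$, and outputs $\poly(q)$ messages. Checking these messages also takes time $k\cdot\poly(q)$. Since $q\le\eps^{-2}$, the total time is $k\cdot\poly(1/\eps)$.
\end{proof}

\section{Conclusion}

A suitably chosen universal sparsifier supports deterministic low-rank approximation in linear time (Theorem \ref{thm:svd}). This gives explicit binary codes of rate $\eps^{2+o(1)}$ that are decodable up to the Johnson radius of their designed distance in linear time (Theorem \ref{thm:main}). Three questions remain.
\begin{enumerate}
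\item Can the overhead $2^{\widetilde O(\sqrt{\log(1/\eps)})}$ be made polylogarithmic in $1/\eps$? Our construction balances a loss of $\poly(h)$ against a loss of $\poly(s)$ per level.
\item Can codes of this rate be efficiently list decoded from a $1/2-\eps^{1-o(1)}$ fraction of errors? Our use of Parseval's identity stops at the Johnson radius.
\item Does Theorem \ref{thm:svd} hold on every sufficiently good expander, without the zig-zag structure?
\end{enumerate}

\end{document}
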